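# Second-Order Asymptotics for the Gaussian Interference Channel with a Weak Cross Link

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine exact second-order coding rate regions for the Gaussian Z-interference channel with weak interference, and for a class of channels with mixed interference. The result holds for every error probability $\varepsilon\in(0,1)$, at every point of the Han–Kobayashi rate-splitting curve where the weakly interfered receiver has a signal-to-interference-plus-noise ratio above 8. At interior points of the curve the region is a half-plane determined by a trivariate Gaussian law. When the condition holds along the whole curve, we also obtain the capacity region and the strong converse. The converse rests on an entropy inequality, proved by repeatedly splitting a distribution into sub-Gaussian components. Near-equality in it forces a superposition structure on every good code, which identifies the joint fluctuations of three information densities.

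## I. Introduction

In an interference channel, two transmitter–receiver pairs share a medium and each receiver wants only its own message. For the Gaussian model, the capacity region is known under strong interference [4], [5], where both receivers can decode both messages. With a weak cross link, the best known strategy is the rate splitting of Han and Kobayashi [4]: part of the interference is decoded and the rest is treated as noise. It is within one bit of capacity [6].

This paper asks how fast the rates of length-$n$ codes with error probability $\varepsilon$ approach the boundary when the interference is only partly decoded. A converse faces two difficulties. It must show that rate splitting is optimal to first order, which has been open even for one-sided interference [10]. It must then find the $\sqrt n$-scale fluctuations of a common layer and a private layer in a code that was not built from layers. We do both when the weakly interfered user has rate above $\log 3$ nats.

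### A. Related Work

Hayashi [14] and Polyanskiy, Poor and Verdú [15] obtained the normal approximation for the point-to-point Gaussian channel. Tan recently found the second-order regions of the Gaussian multiple-access channel (MAC) at its corner points [1] and on its sum-rate face [2], and that of the Gaussian broadcast channel [3]. Half-plane regions on a curved boundary appear in [3] and earlier in Scarlett and Tan [16]. In all these problems the capacity region was already known.

For the interference channel, Le, Tan and Motani [12] found the second-order region under strictly very strong interference. Fong and Tan [13] proved the strong converse under strong interference. Scarlett, Tan and Durisi [17] computed the dispersion of random codes that treat interference as noise. We know of no matching second-order converse in the literature for a channel with a weak cross link.

For the weak Z-interference channel, the two corner points of the capacity region are known [7], [8]. Between them, power control can help [9], and at fixed powers non-Gaussian inputs can beat Gaussian ones [10]. For two-sided weak interference, Gaussian Han–Kobayashi coding can be suboptimal even with power control [11]. Some restriction on the parameters is therefore necessary.

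### B. Main Contribution and Techniques

Our main contribution is a second-order converse matching rate splitting with spherical codebooks. Its proof has three ingredients.

1. A bound, in terms of Fisher information, on the relative entropy from a density to the nearest Gaussian mixture (Proposition 7). The mixture serves as an output distribution for the interfered receiver. The bound addresses an extremal problem raised by Liu [10] and is related to Courtade's reverse entropy power inequality [18].
2. A decomposition of almost every interfering codeword into a cloud center and a private part, read off from the score of the interference plus noise (Proposition 11).
3. Three tests whose weighted conditional means are controlled on average over the codebook, and whose fluctuations given the interfering codeword are jointly Gaussian.

From [1] we take the spherical reduction, the use of rectangular subcodes, variance inflation on an exceptional subspace, and the Brascamp–Lieb treatment of inner products. The use of the Gaussian Poincaré inequality and of dissipation along a Gaussian flow to control information densities follows [19] and [3].

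### C. Notation

Logarithms are natural. Let $\mathsf C(x)=\frac12\log(1+x)$ and $\mathsf V(x)=\frac{x(x+2)}{2(x+1)^2}$, and let $\gamma_t$ be the density of $\mathcal N(0,tI_n)$. We write $h$, $J$ and $\operatorname{Var}$ for differential entropy, Fisher information and the trace of the covariance. For a matrix, $\|\cdot\|$ is the Hilbert–Schmidt norm. The statement $Y=O_r(b_n)$ means $(\mathbb E\|Y\|^r)^{1/r}=O(b_n)$, and similarly for $o_r$. Implicit constants do not depend on $n$.

## II. Problem Setting, Definitions and Main Result

### A. Channel model

The channel is
$$Y_1=X_1+\sqrt c\,X_2+Z^{(1)},\qquad Y_2=X_2+\sqrt a\,X_1+Z^{(2)},$$
where $0<a<1$, $c\ge0$, and the noises are independent standard Gaussians. It is memoryless and has no feedback. The case $c=0$ is the Z-interference channel.

Put $X=\sqrt aX_1$ and $W=X_2$. After rescaling, receiver 1 observes $X+\sqrt{ac}\,W$ in noise of variance $a$, and receiver 2 observes $X+W$ in noise of variance 1.

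### B. Definitions

**Definition 1.** An $(n,M_1,M_2,\varepsilon_n)$-code has independent uniform messages from sets of sizes $M_1,M_2$, one encoder per message, and one decoder per receiver. Every codeword of user $j$ has squared norm at most $nP_j$, where $P_j>0$. The probability that at least one receiver errs is at most $\varepsilon_n$.

**Definition 2.** The $\varepsilon$-capacity region is the closure of the set of $(R_1,R_2)\in\mathbb R_+^2$ for which some code sequence has $\limsup\varepsilon_n\le\varepsilon$ and $\liminf n^{-1}\log M_j\ge R_j$. The second-order region $\mathcal L(\varepsilon;R_1,R_2)$ is the closure of the set of $(L_1,L_2)$ for which some code sequence has $\limsup\varepsilon_n\le\varepsilon$ and
$$\liminf_{n\to\infty}\frac{\log M_j-nR_j}{\sqrt n}\ge L_j,\qquad j=1,2.$$

### C. The rate-splitting curve and its dispersion

Let $P=aP_1$ and $Q=P_2$. For a private power $k\in[0,P]$, put
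$$s=1+k,\qquad \sigma=s+Q,\qquad \Sigma=1+P+Q,$$
$$R_1(k)=\mathsf C\Big(\frac ka\Big)+\mathsf C\Big(\frac{P-k}{\sigma}\Big),\qquad R_2(k)=\mathsf C\Big(\frac Qs\Big).$$
Then $R_1'>0>R_2'$ and $R_1'(k)+\lambda R_2'(k)=0$, where
$$u=\frac{(1-a)\sigma}{Q(a+k)},\qquad \lambda=1+u.$$

Let $G_1,N_1,N_2,N_3$ be independent centered Gaussians with respective variances
$$\mathsf V(k/a),\qquad k+\tfrac12,\qquad sQ,\qquad (P-k)(1+Q),$$
and set
$$G_2=\frac{N_1+N_2}{\sigma}-\frac{N_1}{s},\qquad G_3=\frac{N_1+N_2+N_3}{\Sigma}-\frac{N_1}{s}.\tag{1}$$
The variable $G_1$ belongs to the private layer at receiver 1. The variables $G_2$ and $G_3$ belong to user 2's message at receiver 2, alone and together with the common layer. Define
$$\mathcal D_\varepsilon=\{d\in\mathbb R^3:\ \Pr(G_j\ge-d_j,\ j=1,2,3)\ge1-\varepsilon\}.$$
This set is closed and bounded below. It is convex because Gaussian measures are log-concave.

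Let $\mathcal L_k(\varepsilon)$ be the set of $(L_1,L_2)$ for which some $d\in\mathcal D_\varepsilon$ satisfies
$$\begin{aligned}L_1+\lambda L_2&\le-(d_1+ud_2+d_3),\\ L_2&\le-d_2\quad\text{if }k=0,\\ L_1&\le-d_1\quad\text{if }k=P.\end{aligned}\tag{2}$$
It is closed. For $0<k<P$ it is the half-plane $L_1+\lambda L_2\le-\min_{\mathcal D_\varepsilon}(d_1+ud_2+d_3)$.

### D. Main result

Fix $\varepsilon\in(0,1)$ and $k\in[0,P]$.

**Theorem 1 (Inner bound).** If $c=0$ or $c>\frac{a+k}{a(1+k)}$, then $\mathcal L(\varepsilon;R_1(k),R_2(k))\supseteq\mathcal L_k(\varepsilon)$.

**Theorem 2 (Outer bound).** If $P_2>8(1+k)$, then for every $c\ge0$,
$$\mathcal L(\varepsilon;R_1(k),R_2(k))\subseteq\mathcal L_k(\varepsilon).$$

**Corollary 3 (Optimal second-order region).** Under the hypotheses of both theorems,
$$\mathcal L(\varepsilon;R_1(k),R_2(k))=\mathcal L_k(\varepsilon).$$

At $k=0$, the covariance of $(G_2,G_3)$ is the corner dispersion matrix of [1] for the MAC seen by receiver 2.

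**Corollary 4 (Capacity region and strong converse).** Let $P_2>8(1+aP_1)$, and let $c=0$ or $c>\frac{1+P_1}{1+aP_1}$. Then Corollary 3 applies to every $k$, and for every $\varepsilon\in(0,1)$ the $\varepsilon$-capacity region is
$$\bigcup_{0\le k\le P}[0,R_1(k)]\times[0,R_2(k)].$$

*Proof.* Theorem 1 gives achievability. A pair outside this set either exceeds a single-user capacity or strictly dominates some $(R_1(k),R_2(k))$. The point-to-point strong converse excludes the first case. In the second case, every $(L_1,L_2)$ would be achievable at that point, contrary to Theorem 2. ∎

## III. An Entropy Inequality

Let $\mathcal P$ be the class of positive $C^1$ densities on $\mathbb R^n$ with finite second moment and finite Fisher information. For $S\sim p\in\mathcal P$ and $\rho=-\nabla\log p$, integration by parts gives $\mathbb E\langle\rho(S),S-b\rangle=n$ for every $b$. Stam's inequality [20] gives
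$$-2h(p)\le\theta J(p)-n\log(2\pi e^2\theta)\qquad(\theta>0).\tag{3}$$

Call $p$ *$z$-sub-Gaussian* if $\mathbb Ee^{\langle v,S-\mathbb ES\rangle}\le e^{\|v\|^2/(2z)}$ for all $v$. Define
$$\Delta_z(p)=\inf_\pi D(p\,\|\,\pi*\gamma_{1/z}),$$
where $\pi$ ranges over probability measures on $\mathbb R^n$.

### A. Splitting into sub-Gaussian components

The first lemma is a consequence of the classical optimality conditions of rate-distortion theory [21].

**Lemma 5.** For $p\in\mathcal P$ and $z>0$, the infimum is attained at some $\pi$. Put $q=\pi*\gamma_{1/z}$ and $\xi=-\nabla\log q$. Given $S=y$, draw $B$ from $\gamma_{1/z}(y-b)\pi(db)/q(y)$. Then $B\sim\pi$. For almost every $b$, the conditional density $p_b$ of $S$ lies in $\mathcal P$, has mean $b$ and is $z$-sub-Gaussian.

Moreover, with $T=\mathbb E\|S-B\|^2$ and $\nu=z^2\mathbb E\|B-\mathbb E[B|S]\|^2$,
$$\Delta_z(p)=\mathbb E D(p_B\|\gamma_{1/z}(\cdot-B)),\qquad \mathbb EJ(p_B)=J(p)+\nu,\tag{4}$$
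$$\mathbb E\langle\rho,\xi\rangle=zn-\nu,\qquad \mathbb E\|\xi\|^2=z^2T-\nu,\qquad \mathbb E\,\xi\xi^\top\preceq zI_n.\tag{5}$$

*Proof.* By Fatou's lemma, $-\mathbb E\log(\pi*\gamma_{1/z})(S)$ is lower semicontinuous on the vaguely compact set of sub-probability measures. So a minimizer exists, and it has mass one. Perturbing it toward a point mass gives
$$\mathbb E\big[\gamma_{1/z}(S-b)/q(S)\big]\le1\quad\text{for all }b.\tag{6}$$
The left side has $\pi$-average one, so equality holds $\pi$-almost everywhere. Hence $B\sim\pi$ and $p_b=p\,\gamma_{1/z}(\cdot-b)/q$. This gives the first identity in (4).

Applying (6) at $b+v/z$ gives $\mathbb E_{p_b}e^{\langle v,S-b\rangle}\le e^{\|v\|^2/(2z)}$. Thus $p_b$ has mean $b$ and is $z$-sub-Gaussian.

Let $\bar B=\mathbb E[B|S]$. Then $\xi=z(S-\bar B)$ and $-\nabla\log p_B=\rho-z(B-\bar B)$. The vector $B-\bar B$ is orthogonal to all square-integrable functions of $S$. This gives the formulas for $\mathbb EJ(p_B)$ and $\mathbb E\|\xi\|^2$, and shows that $p_B\in\mathcal P$ almost surely.

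The identity $\mathbb E\langle-\nabla\log p_B,S-B\rangle=n$ gives $\mathbb E\langle\rho,\xi\rangle=zn-\nu$. Finally, $\mathbb E\xi\xi^\top\preceq z^2\mathbb E\operatorname{Cov}(p_B)\preceq zI_n$. ∎

### B. A logarithmic Sobolev inequality for sub-Gaussian densities

Fathi, Indrei and Ledoux [22] improve (3) under a Poincaré inequality. Eldan, Lehec and Shenfeld [23] show that Gaussian mixtures obstruct stability in general. The next lemma improves (3) assuming only sub-Gaussianity.

**Lemma 6.** If $p\in\mathcal P$ is $\beta$-sub-Gaussian and $\omega\ge\beta$, then
$$-2h(p)\le\frac{J(p)-\omega\beta\operatorname{Var}(p)+2n\beta}{\omega+\beta}+n\log\frac{\omega}{2\pi e^2}.$$

*Proof.* Put $\theta=1/(\omega+\beta)$ and $\Phi_g=-2h-\theta J+g\operatorname{Var}$. Let $K(z,g)$ be the supremum of $\Phi_g/n$ over $z$-sub-Gaussian members of $\mathcal P$. We claim:

- (i) $K(z,g)\le-\log(2\pi e^2\theta)$ if $g\le0$.
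- (ii) $K(z,g)\le K(z,g')+(g-g')/z$ if $g\ge g'$.
- (iii) $K(z,g)\le K(z',g)$ if $g\le z-\theta z'^2$.

Claim (i) is (3), and (ii) follows from $\operatorname{Var}\le n/z$.

For (iii), split a $z$-sub-Gaussian $p$ by Lemma 5 with parameter $z'$, and put $V=\operatorname{Var}(B)$. The Donsker–Varadhan inequality with linear test functions gives
$$h(p)-\mathbb Eh(p_B)=\mathbb ED(p_B\|p)\ge zV/2.$$
Also $\mathbb EJ(p_B)-J(p)=\nu\le z'^2V$ and $\operatorname{Var}(p)-\mathbb E\operatorname{Var}(p_B)=V$. Therefore
$$\Phi_g(p)\le\mathbb E\Phi_g(p_B)+(g+\theta z'^2-z)V,$$
which proves (iii).

Let $f(z)=z-\theta z^2$. It is at least $f(\omega)=\omega\beta\theta$ on $[\beta,\omega]$, and it decreases to zero on $[\omega,1/\theta]$. Take a grid $\beta=z_0<\dots<z_N=1/\theta$ of mesh $\delta$, and set $g_j=f(\max\{z_j,\omega\})-\delta$. Then $g_{j+1}\le g_j$ and $g_{j+1}\le z_j-\theta z_{j+1}^2$. By (ii) and (iii),
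$$K(z_j,g_j)\le K(z_{j+1},g_{j+1})+(g_j-g_{j+1})/z_j.$$
Sum over $j$, apply (i) at $j=N$, and let $\delta\to0$:
$$K(\beta,\omega\beta\theta)\le-\log(2\pi e^2\theta)+\int_\omega^{1/\theta}\frac{2\theta z-1}{z}\,dz=\log\frac{\omega}{2\pi e^2}+2\beta\theta.\qquad∎$$

### C. Distance to Gaussian mixtures

**Proposition 7.** For $p\in\mathcal P$, $s>0$ and $0<z\le1/(9s)$,
$$\Delta_z(p)\le\frac n2\big(zs-1-\log(zs)\big)+\frac{1-zs}{2}\big(sJ(p)-n\big).\tag{7}$$

*Proof.* By scaling, take $s=1$. Apply Lemma 5 with parameter $1/5$, and write $J=J(p)$. Expanding $\mathbb E\|\xi-\rho/5\|^2\ge0$ by (5) gives
$$T\ge2n-J+15\nu.$$
Use convexity of relative entropy, then Lemma 6 on each $p_B$ with $(\beta,\omega)=(1/5,1)$:
$$\begin{aligned}2\Delta_z(p)&\le-2\mathbb Eh(p_B)+zT+n\log(2\pi/z)\\&\le\tfrac56(J+\nu)-(\tfrac16-z)T-n\log z-\tfrac53n\\&\le(1-z)J+n(2z-2-\log z)-\tfrac53(1-9z)\nu.\end{aligned}$$
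The last term is nonpositive. ∎

For any mixture $q=\pi*\gamma_{1/z}$, the function $\Psi=-\log q$ has Hessian at most $zI_n$. Hence
$$\Psi(y+w)\le\Psi(y)+\langle\nabla\Psi(y),w\rangle+z\|w\|^2/2.\tag{8}$$
This lets us use (7) against an arbitrary codebook of user 2. Regularity of Gaussian mixtures is also the basis of the corner-point converse in [8].

## IV. Proof of Theorem 2

Subsections A and B reduce the problem to tests that almost every codeword of user 1 must pass. Subsection C bounds the means of the tests. Subsections D and E extract the structure of the two codebooks. Subsections F and G find the joint limit law, and Subsection H concludes.

Write $R_j=R_j(k)$. Fix a code sequence achieving $(L_1,L_2)$ and a small $\eta>0$. Put
$$\alpha=(1-\eta)(1-\varepsilon-\eta),\qquad \ell_j=nR_j+(L_j-\eta)\sqrt n.$$

### A. Spherical reduction and rectangular trimming

As in [1], append one coordinate for each user and let the decoders ignore both. We may then assume $\|X\|^2=nP$ and $\|W\|^2=nQ$ for all codewords, without changing $(L_1,L_2)$.

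**Lemma 8.** For large $n$, there are subsets of the message sets, of sizes at least $\exp(\ell_j+n^{1/4})$, with the following property. Under independent uniform messages on these subsets, the probability that both receivers are correct is at least $\alpha$, conditionally on any one message of either user.

*Proof.* Let $\bar r(\mathcal A,\mathcal B)$ be the average success probability on a nonempty rectangle of messages. Choose the rectangle that maximizes $\bar r(\mathcal A,\mathcal B)(|\mathcal A||\mathcal B|)^\eta$. Comparison with the full code shows that $\bar r\ge1-\varepsilon_n$, and that the rectangle has relative size at least $(1-\varepsilon_n)^{1/\eta}$.

Deleting a row cannot increase the objective. So each row has average at least
$$\bar r\,|\mathcal A|\big[1-(1-1/|\mathcal A|)^{1-\eta}\big]\ge(1-\eta)\bar r.$$
The same argument applies to columns. ∎

From now on, $X$ and $W$ are the independent codewords of this subcode. Conditioning on $X$ means conditioning on user 1's message, which we call a row. Write $Y^\circ=Y-\mathbb E[Y|X]$.

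### B. A row-wise Verdú–Han bound

Suppose receiver $j$'s decision can be simulated from some observation and independent randomness. A *test for user $j$* is the log-ratio $\iota$ of the observation's density given message $j$ to a fixed reference density. The Verdú–Han change of measure [24] gives
$$\Pr(\text{receiver }j\text{ is correct},\ \iota<\ell_j)\le e^{-n^{1/4}}.\tag{9}$$

**Lemma 9.** Suppose a test for user $j$ satisfies $\iota\le\mu(X)+F$, where $\mu\ge-O(n)$ and $F/\sqrt n$ is uniformly integrable. Then the negative part of $(\mu(X)-\ell_j)/\sqrt n$ is uniformly integrable. In particular, $\mathbb E\mu(X)\ge nR_j-O(\sqrt n)$.

*Proof.* By (9) and Markov's inequality, all rows outside a set of probability $o(1/n)$ satisfy
$$\alpha/2\le\Pr(F\ge\ell_j-\mu(X)\mid X).$$
On these rows, $\ell_j-\mu(X)\le(2/\alpha)\mathbb E[|F|\mid X]$. On the others, $\ell_j-\mu(X)\le O(n)$. ∎

### C. Three tests and their means

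Realize the noise at each receiver by its own standard Brownian motion in $\mathbb R^n$, stopped at time $a$ for receiver 1 and at time 1 for receiver 2. Each estimate below involves one receiver, so we write $Z_t$ for either motion.

Let $S_t=X+Z_t$ have density $p_t=e^{-U_t}$, and put
$$\rho_t=\nabla U_t(S_t),\quad H_t=\nabla^2U_t(S_t),\quad J_t=J(p_t),\quad s_t=k+t,$$
$$\varphi(t)=s_t^2J_t-ns_t.$$
Thus $\varphi$ vanishes when $J_t$ is the Fisher information of a Gaussian private layer of power $k$ plus noise.

We use the standard heat-flow identities [20], [25]
$$\tfrac{d}{dt}h(S_t)=\tfrac12J_t,\qquad J_t'=-\mathbb E\|H_t\|^2,\qquad \mathbb E\operatorname{tr}H_t=J_t,$$
$$\rho_t=\mathbb E[Z_t|S_t]/t,\qquad \rho_{t'}=\mathbb E[\rho_t|S_{t'}]=\frac{\mathbb E[Z_{t'}-Z_t|S_{t'}]}{t'-t}\quad(t<t').$$
They give $\mathbb E\rho_t\rho_t^\top\preceq I_n/t$ and
$$h(S_1)-h(S_t)=\frac n2\log\frac s{s_t}+\frac12\int_t^1\frac{\varphi(r)}{s_r^2}\,dr.\tag{10}$$

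The Gaussian Poincaré inequality, applied given $X$, reads
$$\mathbb E\big[(f(X,Z_t)^\circ)^2\big]\le t\,\mathbb E\|\nabla_zf(X,Z_t)\|^2.\tag{11}$$
For $t\in[a,1]$, boundedness of the codewords gives $|U_t(S_t)|=O(n+\|Z_t\|^2)$ and $\|\rho_t\|=O(\sqrt n+\|Z_t\|)$. These facts verify the condition $\mu\ge-O(n)$ for every test below.

**Receiver 1.** The output $Y_1$ can be simulated from $S_a$. The test $\log\gamma_a(Z_a)+U_a(S_a)$ differs from its conditional mean by $O_2(\sqrt n)$, by (11). Lemma 9 gives
$$h(S_a)-h(Z_a)\ge nR_1-O(\sqrt n).\tag{12}$$

**Receiver 2, mixture reference.** User 2 sees the additive noise $S_1$. Since $Q>8s$, the interval $[1/\sigma,1/(9s)]$ has positive length. For $z$ in it, let $q_z=e^{-\Psi_z}$ attain $\Delta_z(p_1)$, and put $\xi_z=\nabla\Psi_z(S_1)$.

By (8), the test $\iota_2=\Psi_z(S_1+W)-U_1(S_1)$ is at most $\mu_2(X)+F_2$, where
$$\mu_2=\mathbb E[\Psi_z(S_1)-U_1(S_1)\mid X]+nzQ/2,$$
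$$F_2=\Psi_z(S_1)^\circ-U_1(S_1)^\circ+\langle\xi_z,W\rangle.$$
By (5) and (11), $F_2=O_2(\sqrt n)$. Proposition 7 gives
$$\mathbb E\mu_2=\Delta_z(p_1)+\frac{nzQ}2\le\frac n2\big(z\sigma-1-\log(zs)\big)+\frac{1-zs}{2s}\,\varphi(1).\tag{13}$$
The first term on the right has its minimum $nR_2$ at $z=1/\sigma$.

**Receiver 2, Gaussian reference.** Let $K=\mathbb EXX^\top$. Let $K_E$ be the part of its spectral decomposition with eigenvalues $\lambda_i>6\Sigma$, and put $e_n=\operatorname{tr}K_E$. Write $X=X_D+X_E$, where $X_E$ is the projection onto the range of $K_E$.

Let $\iota_3$ be the test with reference $\mathcal N(0,\Sigma I_n+K_E)$. With $K_E^+$ the pseudoinverse,
$$Y_2^\top(\Sigma I_n+K_E)^{-1}Y_2\le\|X_D+W+Z_1\|^2/\Sigma+X^\top K_E^+X.$$
Hence $\iota_3\le\mu_3(X)+F_3$, where
$$\mu_3=\frac n2\log(2\pi e\Sigma)-\mathbb E[U_1(S_1)|X]+\frac12\sum_{\lambda_i>6\Sigma}\log\Big(1+\frac{\lambda_i}\Sigma\Big)+\frac{X^\top K_E^+X}{2}-\frac{\|X_E\|^2}{2\Sigma},$$
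$$F_3=\frac1\Sigma\Big[\frac{\|Z_1\|^2-n}2+\langle X_D,Z_1\rangle+\langle X_D+Z_1,W\rangle\Big]-U_1(S_1)^\circ.$$
Since $\mathbb EX_DX_D^\top\preceq6\Sigma I_n$, we have $F_3=O_2(\sqrt n)$. Since $1+\log(1+x)\le x/2$ for $x\ge6$,
$$\mathbb E\mu_3\le\frac n2\log(2\pi e\Sigma)-h(S_1)-\frac{e_n}{4\Sigma}.\tag{14}$$

### D. Recovering the superposition structure

Put $\chi_t=S_t-s_t\rho_t$. For a superposition code whose cloud can be identified from $S_t$, this vector approximates the cloud center. The heat-flow identities give, for $t<t'$,
$$-\varphi'(t)=\mathbb E\|I_n-s_tH_t\|^2,\qquad \mathbb E\|\chi_t-\chi_{t'}\|^2=\varphi(t)-\varphi(t').\tag{15}$$
In particular, $\varphi$ is nonincreasing.

**Lemma 10.** We have $|\varphi(1)|+e_n=O(\sqrt n)$, and $\varphi(t)\le O(\sqrt n)/(t-a)$ uniformly for $a<t\le1$.

*Proof.* Lemma 9 and (13) at $z=1/\sigma$ give $\varphi(1)\ge-O(\sqrt n)$.

Next, note that $R_1+R_2=\frac12\log\frac{s_a\Sigma}{as}$. Apply Lemma 9 to $\iota_3$, and combine (14) with (12) and (10):
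$$\frac12\int_a^1\frac{\varphi(r)}{s_r^2}\,dr+\frac{e_n}{4\Sigma}\le O(\sqrt n).$$
The claims follow from these two bounds and the monotonicity of $\varphi$. ∎

Define the *cloud center* and the *private part* of $X$ by
$$m=\mathbb E[\chi_1|X],\qquad v=X-m=s\,\mathbb E[\rho_1|X].$$
Both have norm $O(\sqrt n)$, and $\mathbb Evv^\top\preceq s^2I_n$.

**Proposition 11.** Uniformly for $a<t\le1$,
$$\mathbb E\|s_t\rho_t-v-Z_t\|^2=O\Big(\frac{\sqrt n}{t-a}\Big).\tag{16}$$
Moreover,
$$\|v\|^2=nk+O_1(n^{3/4}),\qquad \langle v,m\rangle=O_1(n^{3/4}).\tag{17}$$

*Proof.* By Lemma 10, there is $t_0\in[(1+a)/2,1]$ with $-\varphi'(t_0)=O(\sqrt n)$. The Jacobian of $\chi_{t_0}$ as a function of $S_{t_0}$ is $I_n-s_{t_0}H_{t_0}$. So (11) and (15) give $\chi_{t_0}^\circ=O_2(n^{1/4})$.

Also $\chi_1-\chi_{t_0}=O_2(n^{1/4})$ by (15), and hence $\chi_1-m=O_2(n^{1/4})$. Since $\chi_t-m=v+Z_t-s_t\rho_t$, another use of (15) and Lemma 10 proves (16).

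For (17), work at time $t_0$ and drop the subscript on $\rho$, $\chi$ and $H$. For a smooth vector field $f$ with bounded derivatives, integrating by parts twice gives
$$\mathbb E(\langle\rho,f\rangle-\operatorname{div}f)^2=\mathbb E\langle f,Hf\rangle+\mathbb E\operatorname{tr}\big((\nabla f)^2\big).$$
For $f=\rho$ and $f=\chi$, the right side is $O(n^{3/2})$. Indeed, $\mathbb E\|f\|^4=O(n^2)$ and $\mathbb E\|H\|^2+\mathbb E\|\nabla f\|^2=O(n)$.

Furthermore, $\operatorname{div}\chi=n-s_{t_0}\operatorname{div}\rho=O_2(n^{3/4})$. It follows that
$$\|s_{t_0}\rho\|^2=ns_{t_0}+O_2(n^{3/4}),\qquad \langle\rho,\chi\rangle=O_2(n^{3/4}).$$
Substituting $s_{t_0}\rho=v+Z_{t_0}+O_2(n^{1/4})$ and $\chi=m+O_2(n^{1/4})$ gives (17). ∎

### E. Regularity of the user-2 codebook

From now on, fix $z=1/\sigma+n^{-1/3}$ in the test $\iota_2$. Let $\pi,B,T,\nu$ be as in Lemma 5 for $p_1$ and this $z$. By (13) and Lemma 10,
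$$\mathbb E\mu_2\le nR_2+\frac{Q}{2s\sigma}\,\varphi(1)+o(\sqrt n).\tag{18}$$

**Lemma 12.** We have $D(p_1\|\pi*\gamma_s)=o(n)$ and $\xi_z=(v+Z_1)/\sigma+o_2(\sqrt n)$.

*Proof.* Put $\psi(y)=\frac n2(ys-1-\log(ys))$. For every $y>0$, convexity of relative entropy and (4) give
$$D(p_1\|\pi*\gamma_{1/y})-\psi(y)\le\Delta_z(p_1)-\psi(z)+\tfrac12(y-z)(T-ns).$$
By (7) and Lemma 10, $\Delta_z(p_1)-\psi(z)\le O(\sqrt n)$.

At $y=1/\sigma$, the left side is at least $-O(\sqrt n)$, by Lemma 9 applied to the mixture test with parameter $1/\sigma$. Therefore $T-ns\le O(n^{5/6})$. Taking $y=1/s$ now proves the first claim.

By (5) and $zs<1/2$,
$$\mathbb E\|\xi_z-zs\rho_1\|^2=z^2\big(T-ns+\varphi(1)\big)-(1-2zs)\nu\le o(n).$$
The second claim follows from (16). ∎

We use the following form of the entropic Brascamp–Lieb inequality [26], [1, Sec. III-H]. If $\mathbf e$ is a finitely supported random unit vector independent of $Y$, then
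$$\mathbb E\,D\big(P_{\langle\mathbf e,Y\rangle|\mathbf e}\,\big\|\,\mathcal N(0,\sigma)\big)\le\|\mathbb E\,\mathbf e\mathbf e^\top\|_{\rm op}\,D(P_Y\|\gamma_\sigma).\tag{19}$$

**Proposition 13.** Let $\theta$ be a random vector independent of $W$, with $\mathbb E\theta\theta^\top\preceq O(1)I_n$.

- (a) If $\theta=o_2(\sqrt n)$, then $\langle\theta,W\rangle=o_2(\sqrt n)$.
- (b) If $\theta$ is a function of $X$ and $\|\theta\|^2/n\to r$ in $L^1$ for a constant $r$, then $\mathbb E[e^{\mathrm i\langle\theta,W\rangle/\sqrt n}\mid X]\to e^{-Qr/2}$ in probability.

*Proof.* Let $G\sim\gamma_s$ be independent of everything else, and let $g$ be the density of $W+G$. We first show that
$$D(g\|\gamma_\sigma)=o(n).\tag{20}$$

Let $\mathcal A_w$ be the decoding set of the message with codeword $w$. Lemma 8 gives $\Pr(w+S_1\in\mathcal A_w)\ge\alpha$. Put $f_w(y)=\Pr(y+B\in\mathcal A_w)$, so that $\sum_wf_w\le1$. By Lemma 12 and binary data processing, $\mathbb Ef_w(w+G)\ge e^{-o(n)}$ uniformly in $w$.

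The function $i_w(y)=\log[\gamma_s(y-w)/g(y)]$ is Lipschitz with constant $2\sqrt{nQ}/s$. Let $D_w=\mathbb Ei_w(w+G)$ and fix $\delta>0$. By Gaussian concentration, $i_w(w+G)$ exceeds $D_w+\delta n$ with exponentially small probability. A change of measure therefore gives
$$\int f_w\,g\ge e^{-D_w-\delta n-o(n)}.$$
Summing over the messages and applying Jensen's inequality yields $I(W;W+G)\ge nR_2-\delta n-o(n)$. Since $D(g\|\gamma_\sigma)=nR_2-I(W;W+G)$ and $\delta$ is arbitrary, (20) follows.

Let $\kappa_i$ be the eigenvalues of $\mathbb EWW^\top$, and put $r_i=(\kappa_i+s)/\sigma$. By (20) and Gaussian maximum entropy, $\sum_i(r_i-1-\log r_i)=o(n)$. Hence the eigenvalues above $6\sigma$ sum to $o(n)$, and
$$\mathbb E\langle\theta,W\rangle^2\le6\sigma\,\mathbb E\|\theta\|^2+o(n).$$
This proves (a), and also (b) for $r=0$.

For $r>0$, condition on $\|\theta\|^2\ge rn/2$, an event of probability tending to one. Then $\mathbf e=\theta/\|\theta\|$ has $\|\mathbb E\mathbf e\mathbf e^\top\|_{\rm op}=O(1/n)$. By (19), (20) and Pinsker's inequality, the conditional law of $\langle\mathbf e,W+G\rangle$ tends to $\mathcal N(0,\sigma)$ in total variation, in probability. Dividing its characteristic function by that of $\langle\mathbf e,G\rangle\sim\mathcal N(0,s)$ proves (b). ∎

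### F. A refined test for receiver 1

The estimate (16) is void at $t=a$. This is expected, since receiver 1 can decode the private layer there. We therefore build the reference from a slightly noisier observation. Put
$$\tau=n^{-1/3},\qquad t=a+\tau,\qquad \tilde\rho=(S_t-\chi_1)/s_t.$$
Note that $\tilde\rho$ is a function of $(S_t,S_1)$.

Give receiver 1 the triple $(S_a,S_t,S_1)$, and use the reference density
$$p_t(S_t)\,\gamma_{1-t}(S_1-S_t)\,\gamma_\tau(S_t-S_a-\tau\tilde\rho).$$
The resulting test is
$$\iota_1=\log\gamma_a(Z_a)+U_t(S_t)-\langle Z_t-Z_a,\tilde\rho\rangle+\frac\tau2\|\tilde\rho\|^2.$$

**Proposition 14.** We have $\iota_1=\mu_1(X)+F_1$, where
$$\mu_1=\mathbb E[U_t(S_t)|X]-h(Z_a)-\frac{n\tau}{2s_t},$$
$$F_1=\frac{\langle v,Z_a\rangle}{s_a}-\frac{k}{2as_a}\big(\|Z_a\|^2-na\big)+o_1(\sqrt n).\tag{21}$$

*Proof.* Write $Z_t-Z_a=(\tau/t)Z_t+\zeta$. Here $\zeta\sim\gamma_{\tau a/t}$ is independent of $(X,Z_t,Z_1)$, so $\langle\zeta,\tilde\rho\rangle=O_2(\sqrt{n\tau})$.

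We have $s_t\tilde\rho=v+Z_t+O_2(n^{1/4})$. By (17), both $\|\tilde\rho\|^2$ and $\langle Z_t,\tilde\rho\rangle/t$ equal $n/s_t+O_1(n^{3/4})$. So the last two terms of $\iota_1$ sum to $-n\tau/(2s_t)+O_1(n^{5/12})$.

Next, apply (11) and (16) to $U_t(X+Z_t)-\|v+Z_t\|^2/(2s_t)$. This gives
$$U_t(S_t)^\circ=\frac{\|Z_t\|^2-nt+2\langle v,Z_t\rangle}{2s_t}+O_2(n^{5/12}).$$
Replacing $t$ by $a$ on the right costs $O_2(\sqrt{n\tau})$, and (21) follows. ∎

Combine (10) and (14) with $\varphi(r)\ge\varphi(1)$ and $n\tau^2=o(\sqrt n)$. Since
$$\frac12\int_a^1\frac{dr}{s_r^2}=\frac{1-a}{2ss_a}=\frac{uQ}{2s\sigma},$$
we obtain
$$\mathbb E\mu_1+\mathbb E\mu_3\le n(R_1+R_2)-\frac{uQ}{2s\sigma}\,\varphi(1)+o(\sqrt n).$$
Adding $u$ times (18) cancels the code-dependent term $\varphi(1)$:
$$\mathbb E[\mu_1+u\mu_2+\mu_3]\le n(R_1+\lambda R_2)+o(\sqrt n).\tag{22}$$

Each endpoint has one more bound. If $k=0$, then $\varphi(1)=J_1-n\le0$. If $k=P$, then $h(S_t)\le\frac n2\log(2\pi es_t)$. Hence
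$$\begin{aligned}\mathbb E\mu_2&\le nR_2+o(\sqrt n)\quad\text{if }k=0,\\ \mathbb E\mu_1&\le nR_1+o(\sqrt n)\quad\text{if }k=P.\end{aligned}\tag{23}$$

### G. The joint Gaussian limit

**Proposition 15.** The conditional law of $(F_1,F_2,F_3)/\sqrt n$ given $X$ converges weakly, in probability, to the law of $(G_1,G_2,G_3)$.

*Proof.* Put $m'=X_D-v=m-X_E$. By (17) and $e_n=O(\sqrt n)$, the following limits hold in $L^1$:
$$\|v\|^2/n\to k,\qquad \|m'\|^2/n\to P-k,\qquad \langle v,m'\rangle/n\to0.$$
The second-moment matrices of $v$ and $m'$ have bounded operator norm.

With $Z=Z_1$ the noise at receiver 2, define
$$A_1=\frac{\|Z\|^2-n}{2}+\langle v,Z\rangle,\quad A_2=\langle v+Z,W\rangle,\quad A_3=\langle m',Z+W\rangle.\tag{24}$$
By (11), (16) and Lemma 12,
$$U_1(S_1)^\circ=A_1/s+o_2(\sqrt n),\qquad \Psi_z(S_1)^\circ=A_1/\sigma+o_2(\sqrt n).$$
Proposition 13(a), applied to $\xi_z-(v+Z)/\sigma$, gives $\langle\xi_z,W\rangle=A_2/\sigma+o_2(\sqrt n)$. Thus, up to $o_2(\sqrt n)$, the pair $(F_2,F_3)$ is given by (1) with $A_j$ in place of $N_j$.

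Fix $c_1,c_2,c_3\in\mathbb R$, and put $y=c_1v+c_2W+c_3m'$ and $\theta=c_2v+c_3m'$. Gaussian integration over $Z$ gives
$$\mathbb E\big[e^{\mathrm i\sum_jc_jA_j/\sqrt n}\,\big|\,X,W\big]=e^{\mathrm i\langle\theta,W\rangle/\sqrt n}\,e^{-c_1^2/4-\|y\|^2/(2n)}+o(1).$$
Since $\langle v,W\rangle$ and $\langle m',W\rangle$ are $O_2(\sqrt n)$, we have $\|y\|^2/n\to c_1^2k+c_2^2Q+c_3^2(P-k)$ in probability.

Average over $W$ and use Proposition 13(b). The conditional characteristic function given $X$ converges in probability to
$$\exp\Big(-\tfrac12\big[c_1^2(k+\tfrac12)+c_2^2sQ+c_3^2(P-k)(1+Q)\big]\Big),$$
which is that of $(N_1,N_2,N_3)$.

The same Gaussian integration applied to (21) gives the limit $\mathcal N(0,\mathsf V(k/a))$ for $F_1/\sqrt n$. Given $X$, the variable $F_1$ depends only on receiver 1's Brownian motion, so it is independent of $(F_2,F_3)$. ∎

### H. Completion of the proof

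Define
$$d(X)=\frac1{\sqrt n}\big(\mu_1(X)-\ell_1,\ \mu_2(X)-\ell_2,\ \mu_3(X)-\ell_2\big).$$
By Lemma 8 and (9), with probability tending to one over $X$,
$$\alpha\le\Pr\big(F_j/\sqrt n\ge-d_j(X),\ j=1,2,3\,\big|\,X\big)+o(1).$$
Put $\varepsilon'=1-\alpha+\eta$, which is less than 1 for small $\eta$. By Proposition 15, the event
$$\mathcal G_n=\{d(X)+\eta\mathbf 1\in\mathcal D_{\varepsilon'}\}$$
has probability tending to one. By convexity, $\bar d_n=\mathbb E[d(X)|\mathcal G_n]$ satisfies $\bar d_n+\eta\mathbf 1\in\mathcal D_{\varepsilon'}$.

By Lemma 9, the negative parts of the $d_j(X)$ are uniformly integrable. Hence $\Pr(\mathcal G_n)\bar d_n\le\mathbb Ed(X)+o(1)$ in each coordinate. Now (22) gives
$$\bar d_{n,1}+u\bar d_{n,2}+\bar d_{n,3}\le-(L_1+\lambda L_2)+(1+\lambda)\eta+o(1).$$
Likewise, (23) gives $\bar d_{n,2}\le-L_2+\eta+o(1)$ if $k=0$, and $\bar d_{n,1}\le-L_1+\eta+o(1)$ if $k=P$.

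Since $\mathcal D_{\varepsilon'}$ is bounded below and $u>0$, the vectors $\bar d_n$ are bounded. Take a limit point as $n\to\infty$. These limit points remain bounded as $\eta\to0$, and $\varepsilon'\to\varepsilon$. A further limit point lies in $\mathcal D_\varepsilon$ and satisfies (2). Since $\mathcal L_k(\varepsilon)$ is closed, Theorem 2 follows. ∎

## V. Proof of Theorem 1

Fix $d\in\mathcal D_\varepsilon$. If $k=0$, then $G_1=0$ and we may lower $d_1$ to zero. If $k=P$, then $G_2=G_3$ and we may lower $d_2,d_3$ to their minimum.

Choose $\kappa\in\mathbb R$, with $\kappa>0$ if $k=0$ and $\kappa<0$ if $k=P$. Put $k_n=k+\kappa/\sqrt n$. For small $\eta>0$, take the following sizes, up to rounding:
$$\begin{aligned}\log M_{\rm p}&=n\mathsf C(k_n/a)-(d_1+\eta)\sqrt n,\\ \log M_2&=nR_2(k_n)-(d_2+\eta)\sqrt n,\\ \log M_{\rm c}&=n\mathsf C\Big(\frac{P-k_n}{1+k_n+Q}\Big)-(d_3-d_2)\sqrt n.\end{aligned}$$
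User 1 has $M_1=M_{\rm c}M_{\rm p}$ messages.

**Codebooks.** Draw cloud centers $X_{\rm c}$ from $\gamma_{P-k_n}$ and user-2 codewords $W$ from $\gamma_Q$. Condition each on its squared norm lying within 1 below its mean. For each center, draw private parts $X_{\rm p}$ from $\gamma_{k_n}$, conditioned in the same way and also on $\langle X_{\rm c},X_{\rm p}\rangle\in[-1,0]$.

Then $X=X_{\rm c}+X_{\rm p}$ and $W$ meet the power constraints. Each conditioning event has probability at least $n^{-O(1)}$.

**Decoders.** Receiver 2 accepts $(x_{\rm c},w)$ if the ratios of $\gamma_{1+k_n}(y-x_{\rm c}-w)$ to
$$\gamma_{1+k_n+Q}(y-x_{\rm c})\quad\text{and}\quad\gamma_\Sigma(y)$$
exceed $e^{n^{1/4}}$ times $M_2$ and $M_{\rm c}M_2$, respectively.

For receiver 1, put $w'=\sqrt{ac}\,w$ and $Q'=acQ$. It accepts $(x_{\rm c},x_{\rm p},w)$ if the ratios of $\gamma_a(y-x_{\rm c}-x_{\rm p}-w')$ to
$$\gamma_{a+k_n}(y-x_{\rm c}-w'),\quad\gamma_{a+P}(y-w'),\quad\gamma_{a+k_n+Q'}(y-x_{\rm c}),\quad\gamma_{a+P+Q'}(y)$$
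exceed $e^{n^{1/4}}$ times $M_{\rm p}$, $M_1$, $M_{\rm p}M_2$ and $M_1M_2$, respectively. If $c=0$, it ignores $w$ and omits the last two tests. Each receiver outputs its own message from an accepted tuple.

**Wrong tuples.** Each pattern of wrong codewords that changes the receiver's own message corresponds to one ratio. That ratio has mean one when the wrong codewords are unconditioned Gaussians. By Markov's inequality and the union bound, such a tuple is accepted with probability at most $n^{O(1)}e^{-n^{1/4}}$.

**The transmitted tuple.** Consider the first log-ratio at receiver 1 and the two at receiver 2. Center them at
$$n\mathsf C(k_n/a),\qquad nR_2(k_n),\qquad \frac n2\log\frac{\Sigma}{1+k_n}.$$
Up to $o_1(\sqrt n)$, they equal (21) and the combinations (1) of the statistics (24), with $(v,m')=(X_{\rm p},X_{\rm c})$.

The law of $W$ is rotation invariant and $\|W\|^2=nQ+O(1)$, so its one-dimensional projections are asymptotically $\mathcal N(0,Q)$. The calculation in Proposition 15 then gives the limit $(G_1,G_2,G_3)$ after division by $\sqrt n$. So these three tests pass, each with margin $\eta\sqrt n/2$, with probability at least $1-\varepsilon-o(1)$.

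The other tests at receiver 1 cost only $o(1)$:

- If $k<P$, the second test has first-order slack, since $R_1(k)<\mathsf C(P/a)$.
- If $k=P$, the second test has the same fluctuation as the first up to $o_1(\sqrt n)$, and at least as much slack.
- If $c>(a+k)/(as)$, then $Q'>(a+k)Q/s$. This gives $\mathsf C(k/a)+R_2<\mathsf C((k+Q')/a)$ and $R_1+R_2<\mathsf C((P+Q')/a)$. So the last two tests have first-order slack.

Hence deterministic codes with $\limsup\varepsilon_n\le\varepsilon$ exist. Letting $\eta\to0$ shows that the second-order region contains
$$\big(\kappa R_1'(k)-d_1+d_2-d_3,\ \ \kappa R_2'(k)-d_2\big).$$
As $\kappa$ varies over its allowed range, the closure of the set of pairs dominated by these points is exactly the set defined by (2). ∎

## VI. Conclusion and Future Work

We have found the second-order coding region of the Gaussian interference channel with one weak cross link, at every rate-splitting point with $P_2>8(1+k)$. The other cross link may be absent or sufficiently strong. When $P_2>8(1+aP_1)$, the result covers the whole curved boundary and both corner points.

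The result does not cover all parameters. The constant 8 comes from Proposition 7, and we do not claim that it is optimal. It cannot be removed altogether, because at low power the rate-splitting curve is not the boundary [9]. Determining the capacity region where power control is needed remains open.

Theorem 2 also holds when both cross links are weak, but it is not expected to be tight there. A matching result would require decomposing both codebooks at once and finding the joint law of the inner products between their layers.
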